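\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{sectsty}
\allsectionsfont{\sffamily\mdseries\upshape}

\newcommand{\K}{\mathbf{K}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\ov}{\overline}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Categoricity from the First Beth Fixed Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show in $ZFC$ that if an abstract elementary class is categorical in all sufficiently large cardinals, then it is categorical in every cardinal from the first beth fixed point above its L\"owenheim--Skolem number onward. No amalgamation, tameness or large cardinal hypothesis is made. The theorem applies in particular to the atomic models of a theory in an uncountable language. We also show that for every $\kappa \geq \aleph_2$ there is a complete theory in a language of size $\kappa$ whose unique atomic model is not constructible.
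\end{abstract}

\section{Introduction}

A countable complete theory has at most one countable atomic model, by a theorem of Vaught \cite{vaught}, and the reason is that such a model is constructible. For theories in uncountable languages one would like to know both why an atomic model should be the only one of its size, and in which sizes this can happen.

Ulrich \cite{ulrich} studied the first question. He asked whether a unique atomic model of a theory of size $\kappa$ has to be constructible, and proved that the answer is negative for $\kappa = 2^{\aleph_0}$ and independent of $ZFC$ for $\kappa = \aleph_1$. The remaining cardinals are covered by the following.

\vspace{2mm}

\noindent \textbf{Example: Theorem~\ref{example}.} For every $\kappa \geq \aleph_2$ there is a complete theory in a language of size $\kappa$ with exactly one atomic model, and this model is not constructible.

\vspace{2mm}

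Our main concern is the second question. The atomic models of $T$ form an abstract elementary class (AEC) with L\"owenheim--Skolem number at most $|T|$, and we work with an arbitrary AEC $\K$. Write $h(\kappa) = \beth_{(2^\kappa)^+}$. Shelah conjectured that categoricity in one cardinal $\geq h(\LS(\K))$ implies categoricity in all of them \cite[N.4.3]{shelahBook}. The eventual form of the conjecture was recently proved by OpenAI \cite{eventual}:

\begin{theorem}\label{openai}
An AEC that is categorical in unboundedly many cardinals is categorical in all sufficiently large cardinals.
\end{theorem}

This theorem does not say where the categorical cardinals begin, and \cite{eventual} leaves the problem of a numerical bound open. The following was known.

\begin{itemize}
\item OpenAI \cite{obstruction}: the conjectured bound can fail. Under $CH$ there is an AEC with $\LS(\K) = \aleph_0$ that is categorical in all large cardinals but not in $h(\aleph_0)$.
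\item Shelah \cite{sh394}: there is an explicit bound if $\K$ has amalgamation. Vasey \cite{spectrum} obtained the conjectured bound from amalgamation and the weak $GCH$.
\item Vasey \cite{universal}, and Shelah and Vasey \cite{multidim}: there are explicit bounds for universal classes, and bounds in terms of a strongly compact cardinal.
\item Shelah \cite[Chapter IV]{shelahBook}: for general $\K$, a subclass of $\K$ is categorical at suitable fixed points of the beth function.
\end{itemize}

An explicit threshold has also been announced in a preprint of Esp\'indola \cite{espindola}, which we do not use. We prove the following in $ZFC$.

\begin{theorem}\label{submain}
Let $\K$ be an AEC, and let $\chi$ be the least cardinal above $\LS(\K)$ with $\chi = \beth_\chi$. If $\K$ is categorical in all sufficiently large cardinals, then $\K$ is categorical in every cardinal $\lambda \geq \chi$.
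\end{theorem}

So $\chi$ is the supremum of $\LS(\K), h(\LS(\K)), h(h(\LS(\K))), \ldots$. One application of $h$ need not be enough, and $\omega$ applications always are. Our proof does not use Theorem~\ref{openai}. Putting the two together, for every AEC the class of categoricity cardinals is either bounded or contains every $\lambda \geq \chi$. We do not give a numerical bound for the first alternative, and we do not know whether $\chi$ is best possible.

The paper is organized as follows. Section~\ref{Background} collects the tools we quote and states a sharper version of Theorem~\ref{submain}. The Example is in Section~\ref{Example}. In Section~\ref{Saturation} we show that all large models are saturated, and in Section~\ref{Cubes} we construct prime models and finish the proof.

\section{Background, and the Sharp Statement}\label{Background}

General references are \cite{baldwin} and \cite{shelahBook}. We fix an AEC $(\K, \leq)$ and put $\theta = \LS(\K)$. Embeddings of models are always strong embeddings.

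\subsection{Blueprints and Stretching}

A \emph{blueprint} of size $\kappa$ is a functor $\F$ from linear orders to $\K$ that commutes with directed unions and satisfies $|I| \leq |\F(I)| \leq |I| + \kappa$. We regard $\F(I)$ as a submodel of $\F(J)$ when $I \subseteq J$. A finite tuple from $\F(I)$ has the form $t(\ov{i})$, where $\ov{i}$ is an increasing $n$-tuple from $I$ and the \emph{term} $t$ is a tuple from $\F(n)$. We rely throughout on Morley's method \cite{morley}:

\begin{theorem}\label{morley}
Let $\mathfrak{A}$ be a structure with Skolem functions in a language of size $\leq \kappa$, and let $Z \subseteq \mathfrak{A}$ be a linearly ordered set of size $\geq h(\kappa)$. Then there is an Ehrenfeucht--Mostowski functor $Y \mapsto \mathfrak{A}^*(Y)$ such that for each finite $Y$, $\mathfrak{A}^*(Y)$ is isomorphic to the Skolem hull in $\mathfrak{A}$ of an increasing tuple from $Z$, with $Y$ corresponding to that tuple.
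\end{theorem}

Suppose $\kappa \geq \theta$, and we are given at most $\kappa$ models, embeddings, subsets, functions and elements. To \emph{stretch them along} $Z$ is to collect them in one structure $\mathfrak{A}$ and apply Theorem~\ref{morley}. We write $X^*$ for the interpretation of $X$ in $\mathfrak{A}^*(Y)$. The hull of $\emptyset$ is common to $\mathfrak{A}$ and $\mathfrak{A}^*(Y)$, and its elements are the \emph{constants}.

By Shelah's presentation theorem we can choose the Skolem functions so that every hull meets each given model in a strong submodel. By coherence and the union axioms, models then stretch to models and embeddings to embeddings. If a model is given as $\F(I)$, with $\F$ of size $\leq \kappa$, we include $I$, the terms, and functions choosing indices for each element. Then $\F(I)^* = \F(I^*)$. In particular, if $\K$ has a model of size $\geq h(\theta)$ then it has a blueprint of size $\theta$.

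\subsection{Amalgamation in One Cardinal}

The next theorem is an application of the weak diamond of Devlin and Shelah, due to Shelah and Villaveces \cite[1.2.4]{shvi}; see also the introduction of \cite{multidim}. It needs no hypothesis beyond $ZFC$.

\begin{theorem}\label{wd}
Let $\nu \geq \theta$, and let $\nu'$ be least with $2^{\nu'} > 2^\nu$. If $\K$ is categorical in every cardinal in $[\nu, \nu']$, then $\K$ has amalgamation in some $\mu \in [\nu, \nu')$.
\end{theorem}

We also use the following standard consequence of amalgamation \cite[II.1.14, II.1.16]{shelahBook}.

\begin{theorem}\label{monster}
Suppose $\mu \geq \theta$, and $\K$ is categorical in $\mu$, has amalgamation in $\mu$, and has a model of size $\mu^+$. Suppose there are at most $\mu$ Galois types over the model of size $\mu$. Then that model has an extension of size $\mu$ which is universal over it. Moreover there is a model of size $\mu^+$ in which every isomorphism between strong submodels of size $\mu$ extends to an automorphism.
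\end{theorem}

\subsection{The Main Theorem}

Let $\chi_0 < \chi_1 < \cdots$ be the first $\omega$ beth fixed points above $\theta$, and let $\chi_\omega$ be their supremum. Each of these cardinals has cofinality $\omega$ and is closed under $h$.

\begin{theorem}\label{main}
Suppose that for some $\mu > \chi_\omega$, $\K$ is categorical in $\mu$ and in $\mu^+$ and has amalgamation in $\mu$. Then $\K$ is categorical in every $\lambda \geq \chi_0$.
\end{theorem}

By Theorem~\ref{wd} the hypothesis holds if $\K$ is categorical throughout an interval $[\nu, 2^\nu]$ with $\nu > \chi_\omega$. So Theorem~\ref{submain} follows.

There are two difficulties. Morley's method shows that a large model realizes types of finite tuples, but without amalgamation in small cardinals one cannot realize an infinite tuple one element at a time, since the construction breaks at limit stages. We instead make $\omega$ passes, and in each pass realize a maximal independent set all at once (Theorem~\ref{climb}). The second difficulty is that the models of size between $\chi_0$ and $\mu$ are not known to have large extensions. We deal with this by building prime models inside them, with sets of size $< \chi_0$ in the role of finite sets.

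Several ingredients are adapted from earlier work. Convergence and tameness in Ehrenfeucht--Mostowski models go back to Shelah \cite{sh394}, \cite[Chapter IV]{shelahBook}, and Lemma~\ref{dom} is a variant of his construction of reduced triples. Minimal types and Vaughtian pairs are used as in \cite{bl} and \cite{gv}. The induction on cubes follows the pattern of Shelah's excellent classes \cite{sh87}. Systems generated by points of a minimal type also appear in \cite{eventual}, and from there we take the idea, used in Section~\ref{allsmall}, of passing to a larger cardinal to treat all short tuples of a model at once.

\section{A Unique Atomic Model that is not Constructible}\label{Example}

This section is independent of the later ones.

\begin{theorem}\label{example}
For every $\kappa \geq \aleph_2$ there is a complete theory in a language of size $\kappa$ which has a unique atomic model and no constructible model.
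\end{theorem}

Let $W$ be the set of finite subsets of $\kappa$, and for $a \in \kappa$ let $W_a = \{y \in W : a \notin y\}$. Write $=^*$ for equality modulo a finite set.

\begin{lemma}\label{trivial}
Suppose $s_a : W_a \to 2$ for $a \in \kappa$, and $s_a =^* s_b$ on $W_a \cap W_b$ for all $a, b$. Then there is $s : W \to 2$ with $s =^* s_a$ on each $W_a$.
\end{lemma}
\begin{proof}
Let $s'(y) = s_k(y)$, where $k < \omega$ is least with $k \notin y$. Then $s' =^* s_k$ on $W_k$ for all $k < \omega$. After subtracting $s'$ modulo $2$, the support $E_a$ of each $s_a$ meets every $W_k$ in a finite set, and so is countable.

By Hajnal's free set theorem \cite{hajnal} there is an uncountable $Z \subseteq \kappa$ such that $z \notin \bigcup E_{z'}$ for distinct $z, z' \in Z$. For such $z, z'$ both supports lie in $W_z \cap W_{z'}$, so $E_z =^* E_{z'}$. Let $E$ be one of these supports. Given any $a$, choose $z \in Z \setminus \bigcup E_a$. Then $E_a \subseteq W_z$, so $E_a =^* E_z \cap W_a =^* E \cap W_a$. Thus the characteristic function of $E$ works.
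\end{proof}

We define a structure $\mathfrak{A}$ as follows.

\begin{itemize}
\item It is the disjoint union of unary predicates $T_y$ ($y \in W$) and $V_a$ ($a \in \kappa$). Here $T_y$ is a copy of $2$, and $V_a$ is the set of finitely supported functions $W_a \to 2$.
\item For $y \in W_a$ there is the evaluation map $\pi_{a,y} : V_a \to T_y$.
\item For $a, b \in \kappa$, possibly equal, and finite $D \subseteq W_a \cap W_b$, the relation $R_{a,b,D}$ holds of $(v, w) \in V_a \times V_b$ when $D = \{y \in W_a \cap W_b : v(y) \neq w(y)\}$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{example}]
Adding a finitely supported function $W \to 2$ is an automorphism of $\mathfrak{A}$. Suppose two finite tuples lie in the same predicates, and the same equalities, evaluations and relations $R_{a,b,D}$ hold among their entries. This is expressed by one formula. The differences of corresponding entries agree on the overlaps of their domains, so they extend to a single finitely supported function, and the tuples are conjugate. Hence $\mathfrak{A}$ is atomic.

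Let $\mathfrak{B} \equiv \mathfrak{A}$ be atomic. Each of its finite tuples has a type realized in $\mathfrak{A}$. Identify each $T_y^{\mathfrak{B}}$ with $2$. The evaluation maps then identify $V_a^{\mathfrak{B}}$ with the $=^*$-class of some $s_a : W_a \to 2$, and the $s_a$ are as in Lemma~\ref{trivial}. Subtracting $s$ gives an isomorphism $\mathfrak{B} \cong \mathfrak{A}$.

A constructible model is atomic, so suppose $\mathfrak{A}$ has a construction. Let $X$ be a countable elementary submodel of a large $H(\Omega)$ containing it, and let $A = \mathfrak{A} \cap X$. Then $A$ is closed under the parameters used in the construction, so $\mathfrak{A}$ is atomic over $A$, as in Ressayre's uniqueness proof (see \cite{tz}). Take $a \in \kappa \setminus X$ and $v \in V_a$. Given a finite $\ov{b} \in A$, choose $y \in W \cap X$ such that $T_y$ misses $\ov{b}$ and $y$ contains every $a'$ for which $V_{a'}$ meets $\ov{b}$. Adding the characteristic function of $\{y\}$ fixes $\ov{b}$ and changes $\pi_{a,y}(v) \in A$. So no formula over $\ov{b}$ isolates $tp(v/A)$, a contradiction.
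\end{proof}

\section{Saturating the Large Models}\label{Saturation}

\subsection{Setup}

For the rest of the paper $\mu$ is as in Theorem~\ref{main}. In this section \emph{small} means of size $< \chi_\omega$. Fix a blueprint $\Phi$ of size $\theta$ and let $\C = \Phi(\mu^+)$. A \emph{base} is a strong submodel of $\C$ of size $\mu$.

If there were $\mu^+$ Galois types over a model of size $\mu$, we could realize them all in a model of size $\mu^+$. But $\C$ realizes only $\mu$ Galois types over each $\Phi(\delta)$. So Theorem~\ref{monster} applies, and every embedding of a base into $\C$ extends to an automorphism. By a \emph{type} over $A \subseteq \C$ we mean an orbit of $\mathrm{Aut}(\C/A)$, and we write $C \equiv_A C'$ for equality of types. Sets are identified with enumerations of them.

Let $\F$ be a blueprint of small size and let $|I| \leq \mu$. We compute types in $\F(I)$ by embedding $\F(I')$ into $\C$, for some $I' \supseteq I$ of size $\mu$. Since linear orders can be amalgamated, the result does not depend on the choices, and maps induced by order embeddings preserve types. We record two consequences.

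\begin{itemize}
\item[(C)] If $\theta \leq \kappa \leq \nu$ are small, then there are at most $\nu^\kappa$ types of $\kappa$-tuples over a set of size $\nu$. This is because a set of $\nu$ ordinals has only $\nu$ cuts.
\item[(S)] When $\F(I)$ is stretched, the isomorphisms of hulls in Theorem~\ref{morley} preserve types. So if we stretch $\C$ and take $|Y| = \mu$, we may regard $\C^*$ as a base containing the constants. Each finite tuple of $\C^*$ is then conjugate over the constants to a tuple of $\C$ lying in the corresponding named subsets.
\end{itemize}

\begin{lemma}\label{conj}
Let $A$ be small. Any two bases containing $A$ are conjugate over $A$, and each of them realizes every type of a small tuple over $A$.
\end{lemma}
\begin{proof}
There is a club of $\delta > \mu$ such that for each $\gamma \in [\mu, \delta)$, some $\Phi(\gamma')$ with $\gamma' < \delta$ is universal over $\Phi(\gamma)$. If $\delta < \delta'$ are in the club and have cofinality $\chi_\omega^+$, then by back-and-forth $\Phi(\delta) \cong \Phi(\delta')$ over any $\Phi(\gamma)$ with $\gamma < \delta$. A base containing $A$ is $g\Phi(\delta)$ for some automorphism $g$, and so it is conjugate over $A$ to $g\Phi(\delta')$ for every such $\delta'$. Since $g\Phi(\delta') = \Phi(\delta')$ on a club, both claims follow.
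\end{proof}

\begin{lemma}\label{basic}
Let $\kappa \geq \theta$ be small, and let $M \in \K$ have size $\geq h(\kappa)$.
\begin{enumerate}
\item Every strong submodel of $M$ of size $\leq \kappa$ embeds into $\C$.
\item If $M \leq \C$ and $A \subseteq M$ has size $\leq \kappa$, then $e(A) \equiv A$ for every embedding $e : M \to \C$.
\item For such $M$ and $A$, every type of a finite tuple over $A$ is realized in $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Stretch the objects mentioned along $M$, with the submodel or $A$ among the constants, and take $|Y| = \mu$. For (1), $M^*$ embeds into $\C$. For (2), $e^*$ is an embedding of a base. For (3), the base $M^*$ realizes the type by Lemma~\ref{conj}, and hence so does $M$ by (S).
\end{proof}

Let $I_0 \subseteq I$ be linear orders. A \emph{gap} of $I_0$ is a maximal convex subset of $I$ disjoint from $I_0$. Given $K \subseteq J \subseteq I$, say that $K$ is $\kappa$-\emph{thick in} $J$ \emph{over} $I_0$ if $J \cap I_0 \subseteq K$ and every gap $G$ satisfies one of the following:
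\begin{itemize}
\item $G \cap J$ has at most one element, and is contained in $K$;
\item $G \cap K$ contains an increasing sequence of length $h(2^\kappa)$.
\end{itemize}

\begin{lemma}\label{fill}
Let $\kappa \geq \theta$ be small, let $\F$ be a blueprint of size $\leq \kappa$, and let $A(I) \subseteq \F(I)$ be a subfunctor commuting with directed unions. Suppose $I_0 \subseteq I_1 \subseteq I$, with $|I_1| \leq \kappa$ and $|I| \leq \mu$, and $K$ is $\kappa$-thick in $J \subseteq I$ over $I_0$. Suppose $D, D' \subseteq \F(I_1)$ have the same type over $A(K)$. Then there are an order $I^* \supseteq I_1$ and an embedding $\pi : I_0 \cup J \to I^*$ over $I_0$, such that in $\F(I^*)$ they have the same type over $A(\pi J)$.

In particular, if $I_1 = I_0$ then $D \equiv_{A(J)} D'$.
\end{lemma}
\begin{proof}
Put $\F(I)$ inside $\C$, and let $f$ be an automorphism over $A(K)$ taking $D$ to $D'$. There are at most $2^\kappa$ gaps. Name $f$, $K$, the elements of $I_1$, and the elements of $J$ in gaps of the first kind. For each gap $G$ of the second kind, name an increasing map from $Z = h(2^\kappa)$ into $G \cap K$. Stretch along $Z$, and take $Y$ of size $\mu$ containing a copy of $J$. Then $J$ embeds into $K^*$ over $I_0$, and $f^*$ is an automorphism of a base which fixes $A(K^*)$ and takes $D$ to $D'$. The last sentence holds because $\pi$ preserves types.
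\end{proof}

\subsection{Global Types}

A \emph{global type} $p$ assigns a type $p|A$ to each $A \subseteq \C$ of size $\leq \mu$, in such a way that for some sequence $(c_\xi : \xi < \mu^+)$ of finite tuples, each $p|A$ is realized by $c_\xi$ for all large $\xi$. Automorphisms of $\C$ act on global types. By the $\Delta$-system lemma, every $\mu^+$-sequence of $n$-tuples has a subsequence $t(\ov{i}, \ov{j}_\xi)$ with $\ov{i} < \ov{j}_0 < \ov{j}_1 < \cdots$. This subsequence defines a global type, which we say is \emph{given by} $(t, \ov{i})$.

A family of tuples \emph{converges to} $p$ if for each small $A$, all but at most $|A| + \theta$ of its members realize $p|A$. Families may have repetitions.

\begin{lemma}\label{converge}
\begin{enumerate}
\item If $p$ is given by $(t, \ov{i})$ and $\ov{i} < \ov{j}_0 < \ov{j}_1 < \cdots$, then the family $t(\ov{i}, \ov{j}_\xi)$ converges to $p$.
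\item If $\sigma \geq \theta$ is small, then every family of $\sigma^+$ many $n$-tuples has a subfamily of size $\sigma^+$ converging to a global type.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show the following. Let $(\ov{j}_\xi)$ be a well-ordered sequence of finite tuples from a linear order $I$, indiscernible for quantifier-free formulas. Let $I_0 \subseteq I$ be small and put $\kappa = |I_0| + \theta$. Then all but $\kappa$ of the $t(\ov{j}_\xi)$ have the same type over $\Phi(I_0)$.

Each coordinate is monotone. So the sequence splits into at most $\kappa$ intervals, each indiscernible over $I_0$. Suppose two infinite intervals give different types. Let $\nu = 2^\kappa$, and take an order $L$ of size $\nu$ with at least $\nu^+$ cuts. By compactness there is a linear order containing an $L$-indexed sequence of the same pattern, and a copy of $I_0$ for each of $\nu^+$ cuts, such that the two sides of the cut look over that copy like the two intervals. The copies of $\Phi(I_0)$ have $\nu^+$ different types over a set of size $\nu$. This contradicts (C).

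Now (1) follows, after continuing the sequence to length $\mu^+$. For (2), thin the family to one of the form $t(\ov{j}_\xi)$, where $(\ov{j}_\xi : \xi < \sigma^+)$ is indiscernible and lies below some $\delta \geq \mu$. Continue this sequence to length $\mu^+$ in an order $I \supseteq \delta$ of size $\mu^+$, and identify $\Phi(I)$ with $\C$ over $\Phi(\delta)$. A subsequence of the long sequence defines a global type. By the first paragraph the whole sequence converges to it.
\end{proof}

We fix four cardinals, all less than $\chi_0$:
\[ \rho = h(2^\theta), \qquad \rho_1 = h(\rho^+), \qquad \rho_2 = 2^{\rho_1}, \qquad \rho_3 = h(\rho_2). \]

\begin{lemma}\label{tame}
Global types that agree on all sets of size $\leq \rho$ are equal.
\end{lemma}
\begin{proof}
Let them be $p$ and $q$, given by $(t, \ov{i})$ and $(t', \ov{i})$. Adding dummy indices, we can suppose the terms have the same arity. Let $\delta \geq \mu$ be above $\ov{i}$. Form $J$ from $\delta$ by inserting a copy of $\rho$ in each of the finitely many intervals determined by $\ov{i}$, and let $K$ consist of $\ov{i}$ and these copies. Embed $\Phi(J + [\delta, \delta + \mu))$ into $\C$ over $\Phi(\delta + \mu)$.

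The tuples $t(\ov{i}, \ov{j})$ with $\ov{j}$ in $[\delta, \delta + \mu)$ all have one type over $\Phi(K)$. By Lemma~\ref{converge} it is $p|\Phi(K)$. The same holds for $t'$ and $q$, so $t(\ov{i}, \ov{j}) \equiv_{\Phi(K)} t'(\ov{i}, \ov{j})$. Lemma~\ref{fill}, with $I_0 = \ov{i}\,\ov{j}$, gives $p|\Phi(\delta) = q|\Phi(\delta)$.
\end{proof}

Say that $p$ is \emph{based on} $A$ if $A$ contains a family of size $\rho^+$ converging to $p$. Such a family determines $p$. So $p$ is then fixed by $\mathrm{Aut}(\C/A)$.

If $p$ and $q$ are given by $(t, \ov{i})$ and $(t', \ov{i})$, let $p \otimes q$ be the global type defined by the pairs $(t(\ov{i}, \ov{j}), t'(\ov{i}, \ov{j}'))$ with $\ov{j} < \ov{j}'$ large. If $p$ and $q$ are based on $A$, then $cd \models (p \otimes q)|A$ just when $c \models p|A$ and $d \models q|Ac$.

\begin{lemma}\label{bases}
Let $B$ be a base.
\begin{enumerate}
\item Every finite tuple realizes $p|B$ for exactly one $p$ based on $B$. There are at most $\mu$ global types based on $B$, and they are closed under $\otimes$.
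\item If $p$ is based on $B$ and $c$ realizes $p$ over every subset of $B$ of size $\rho$, then $c \models p|B$.
\item Suppose $B$ is the union of an increasing chain of bases $B_i$, and $p$ is based on $B_0$. If $c \models p|B_i$ for all $i$, then $c \models p|B$.
\item (Symmetry) $p \otimes q$ and $q \otimes p$ differ only in the order of the variables.
\end{enumerate}
\end{lemma}
\begin{proof}
We can suppose $B = \Phi(\delta)$ with $\delta$ of cofinality $\chi_\omega^+$. The types given by $(t, \ov{i})$ with $\ov{i} < \delta$ are based on $B$, and every finite tuple realizes one of them over $B$. Suppose two types based on $B$ agree on its subsets of size $\rho$. By Lemma~\ref{conj}, any set of size $\rho$ can be moved into $B$ over the two converging families. So the types are equal by Lemma~\ref{tame}. This proves (1) and (2).

For (3), apply (2) if the chain has cofinality $> \rho$. Otherwise let $c \models q|B$ with $q$ based on $B$. Then $q$ is based on some $B_i$, so $q = p$.

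For (4), let $|A| \leq \rho$ and choose $d = t'(\ov{i}, \ov{j}')$ with $\rho^+$ successive blocks $\ov{j}$ lying above $\ov{i}$ and the indices of $A$, and below $\ov{j}'$. By Lemma~\ref{converge}, $t(\ov{i}, \ov{j})$ realizes $p|Ad$ for one of these blocks, and also for some block above $\ov{j}'$. So the two products agree on $A$, and Lemma~\ref{tame} applies.
\end{proof}

\begin{lemma}\label{dom}
Let $p$ be based on the base $B$, and let $c \models p|B$. There is a base $B' \supseteq Bc$ such that for every $q$ based on $B$, every realization of $q|Bc$ realizes $q|B'$.
\end{lemma}
\begin{proof}
Suppose not. By Lemma~\ref{conj} the statement then fails for every base containing $B$ over which $c$ realizes $p$. We build continuous increasing chains of bases $B_\xi \leq B'_\xi$, for $\xi < \mu^+$, with $B_0 = B$, $c \in B'_0$ and $c \models p|B_\xi$. At stage $\xi$ choose $q_\xi$ based on $B_\xi$, and $d_\xi$ realizing $q_\xi|B_\xi c$ but not $q_\xi|B'_\xi$. By symmetry $c \models p|B_\xi d_\xi$, so we can put $d_\xi$ into $B_{\xi+1}$. At limits use Lemma~\ref{bases}(3).

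Let $r_\xi$ be based on $B'_\xi$, with $d_\xi \models r_\xi|B'_\xi$. If $\xi$ has cofinality $\rho^{++}$ then $r_\xi$ is based on an earlier $B'_\zeta$. By Fodor's lemma and Lemma~\ref{bases}(1), $r_\xi$ has a constant value $r$ on an unbounded set $E$. Shrink $E$ so that $(d_\xi : \xi \in E)$ defines a global type $r'$ and converges to it. For large $\xi \in E$, $r'$ is based on $B_\xi$. The later $d_\eta$ realize both $r$ and $r'$ over $B'_\xi$, so $r = r'$. Thus $r$ is based on $B_\xi$, and so $r = q_\xi$. This contradicts the choice of $d_\xi$.
\end{proof}

Let $\alpha$ be a small ordinal and let $p_i$, $i < \alpha$, be based on the base $B$. Call $(c_i : i < \alpha)$ an \emph{independent realization} of $(p_i)$ over $B$ if $c_i \models p_i|B\ov{d}$ for each $i$ and each finite $\ov{d}$ from $(c_j : j < i)$. Equivalently, every finite subsequence realizes the corresponding product over $B$.

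\begin{lemma}\label{unique}
Any two independent realizations $(c_i)$, $(c'_i)$ of $(p_i)$ over $B$ are conjugate over $B$.
\end{lemma}
\begin{proof}
We build a continuous chain of isomorphisms $f_i : B_i \to B'_i$ between bases, starting from the identity on $B$. We require that $f_i(c_j) = c'_j$ for $j < i$, and that the tails from $i$ onward be independent realizations over $B_i$ and $B'_i$ respectively. Given $f_i$, extend it to an automorphism taking $c_i$ to $c'_i$. Let $B_{i+1}$ be given by Lemma~\ref{dom} for $B_i$ and $c_i$, and let $B'_{i+1}$ be its image. Applying that lemma to products shows that the tails stay independent. At limits apply Lemma~\ref{bases}(3) to products. Finally $f_\alpha$ extends to an automorphism.
\end{proof}

\subsection{Types over Smaller Models}

\begin{lemma}\label{transfer}
Let $\kappa \geq \rho^+$ be small, and let $A \subseteq M \leq \C$ with $|A| \leq \kappa$ and $h(\kappa) \leq |M| \leq \mu$. Suppose we have at most $\kappa$ triples $(c, d, p)$, where $c, d$ are finite tuples, $p$ is based on $A$, and $c \models p|Md$. Then there is a base $B \supseteq A$ with $c \models p|Bd$ for all of the triples.

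In fact we can stretch $\C$ along $M$, together with any $\kappa$ further objects, so that $B = M^*$ works whenever $|Y| = \mu$.
\end{lemma}
\begin{proof}
For each triple let $p$ be given by $(t, \ov{i})$. Choose $\delta$ above all the $\ov{i}$, with $M$ and all the $d$ in $\Phi(\delta)$. For each triple choose successive blocks $\ov{j}_\xi$ ($\xi < \rho^+$) above $\delta$, and an automorphism $f$ over $Md$ taking $c$ to $t(\ov{i}, \ov{j}_0)$. Name all of this and the elements of $A$, and stretch along $M$.

The constants $t(\ov{i}, \ov{j}_\xi)$ converge to $p$ and have a common type over the base $\Phi(\delta^*)$. By Lemma~\ref{bases}(2) that type is $p|\Phi(\delta^*)$. Since $f^*$ fixes $M^*d$, we get $c \models p|M^*d$.
\end{proof}

\begin{lemma}\label{global}
Let $M \leq \C$.
\begin{enumerate}
\item If $|M| \geq \rho_1$, then global types that are based on $M$ and agree on its subsets of size $\rho_1$ are equal.
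\item Suppose $\sigma = \sigma^{\rho^+}$ is small and infinite, $|M| \geq h(\sigma)$, and $c$ is a finite tuple. Then $M$ contains a family of size $\sigma^+$ converging to a global type which $c$ realizes over every subset of $M$ of size $\leq \sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take a strong submodel of size $\rho_1$ on which both types are based, and a common realization over it. Apply Lemma~\ref{transfer} with $\kappa = \rho^+$, and then Lemma~\ref{bases}(1).

(2) Build an increasing chain $(A_\xi : \xi < \sigma^+)$ of subsets of $M$ of size $\sigma$. By Lemma~\ref{basic}(3) we can put a realization $c_\xi$ of $tp(c/A_\xi)$ into $A_{\xi+1}$. At most $\sigma$ global types are based on $A_\xi$. For each of them, if $c$ fails to realize it over some subset of $M$ of size $\sigma$, put such a subset into $A_{\xi+1}$.

Some subfamily of $(c_\xi)$ of size $\sigma^+$ converges, say to $p$. Then $c \models p|A_\xi$ for every $\xi$. As $p$ is based on some $A_\xi$, it is as required.
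\end{proof}

\begin{lemma}\label{wf}
Let $M_0 \leq M_1 \leq \cdots \leq \C$ be an $\omega$-chain of models of one small size $\geq \rho_3$. Suppose $p_k$ is based on $M_k$, $c_k \models p_k|M_k$, and $c_{k+1} \equiv_{M_k} c_k$. Then $p_k$ is eventually constant.
\end{lemma}
\begin{proof}
Choose $g_k \in \mathrm{Aut}(\C/M_k)$ with $g_k c_k = c_{k+1}$, and let $G_k = (g_{k-1} \cdots g_0)^{-1}$. The maps $G_k \restriction M_k$ cohere, and so define an embedding $e$ of $M = \bigcup_k M_k$ into $\C$. Also $c_0$ realizes $G_k p_k$ over $eM_k$.

Apply Lemma~\ref{global}(2) to $c_0$ and $eM$, with $\sigma = \rho_2$. The resulting type $q$ is based on $eM_k$ for all large $k$. For those $k$ we have $q = G_k p_k$ by Lemma~\ref{global}(1). Since $g_k$ fixes $p_k$, it follows that $p_{k+1} = p_k$.
\end{proof}

\subsection{Realizing Infinite Tuples}

\begin{theorem}\label{climb}
Let $\kappa \geq \rho_2$ be small, and put $\kappa_1 = h(\kappa)$ and $\sigma = 2^{h(\kappa_1)}$. Suppose $M \leq \C$ has size $\geq h(\sigma)$, and $A \subseteq M$ and $C \subseteq \C$ have size $\leq \kappa$. Then $C$ is conjugate over $A$ to a subset of $M$.
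\end{theorem}
\begin{proof}
We define a chain $M_0 \leq M_1 \leq \cdots \leq M$ of models of size $\kappa_1$ containing $A$, and automorphisms $g_k$ over $M_k$. For a finite tuple $c$ from $C$, write $c^0 = c$ and $c^{k+1} = g_k c^k$.

At stage $k$, apply Lemma~\ref{global}(2) with this $\sigma$ to each $c^k$, getting $p^k_c$. Choose $M_k$ so that all these types are based on it, and choose $M'$ of size $\sigma$ with $M_k \leq M' \leq M$. Lemma~\ref{transfer}, applied to $M_k \subseteq M'$, gives a base $B \supseteq M_k$ with $c^k \models p^k_c|B$ for all $c$.

Go through the elements of $C$ in some well-order. Select $c$ if $c^k \models p^k_c|Bd^k$ for every finite tuple $d$ of previously selected elements. Let $(c_i : i < \alpha)$ list the selected elements, and let $p_i = p^k_{c_i}$. Thus $(c^k_i)$ is an independent realization of $(p_i)$ over $B$.

Since $M$ contains a family of size $\sigma^+$ converging to $p_i$, we can successively choose $b_i \in M$ realizing $p_i$ over $M' \cup \{b_j : j < i\}$. By Lemma~\ref{transfer} again, $(b_i)$ is an independent realization of $(p_i)$ over some base containing $M_k$. By Lemmas~\ref{conj} and~\ref{unique} there is an automorphism $g_k$ over $M_k$ taking each $c^k_i$ to $b_i$. This ends stage $k$.

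Fix an element $c \in C$. By Lemma~\ref{wf} there is $k$ with $p^k_c = p^{k+1}_c$; call this type $p$. We claim that $c$ was selected at stage $k$. Let $d$ be a finite tuple of previously selected elements. Then $d^{k+1} \in M$, so $c^{k+1} \models p|M_k d^{k+1}$, and hence $c^k \models p|M_k d^k$. Also $c^k d^k \models r|M_k$, where $r = p^k_{cd}$.

Let $A_0 \subseteq M_k$ be a set of size $\rho^+$ on which $p$ and $r$ are based. Lemma~\ref{transfer} gives a base $B' \supseteq A_0$ with $c^k d^k \models r|B'$ and $c^k \models p|B'd^k$. As $c^k d^k$ also realizes $r|B$, some automorphism over $A_0 c^k d^k$ takes $B'$ to $B$. So $c^k \models p|Bd^k$, which proves the claim.

It follows that $c^{k+1} \in M$. Then almost every member of a family of size $\rho^+$ converging to $p^{k+1}_c$ equals $c^{k+1}$, so $c^{k+1} \in M_{k+1}$. Define the embedding $e$ of $M_\omega = \bigcup_k M_k$ from the $g_k$ as in Lemma~\ref{wf}. It fixes $A$, and we have shown that $C \subseteq eM_\omega$. By Lemma~\ref{basic}(2), $e^{-1}C \equiv_A C$.
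\end{proof}

\section{Producing Prime Models over Cubes}\label{Cubes}

\subsection{Setup}

From now on $\chi$ denotes one of the $\chi_j$, $j < \omega$. \emph{Small} now means of size $< \chi$, and a model is \emph{big} if it has size $\geq \chi$. Big models are not assumed to embed into $\C$.

Let $a$ be a tuple of small length $\leq \kappa$ from a big model $M$, where $\kappa \geq \theta$. Choose a small $M_0 \leq M$ of size $\geq h(\kappa)$ containing $a$, and embed $M_0$ into $\C$. The \emph{type} of $a$ is the type of its image. By Lemma~\ref{basic}(1) and (2) this is well defined, does not depend on $j$, and agrees with our earlier uses of the word. A map between subsets of big models is \emph{elementary} if it preserves the types of small tuples. We have the following facts.

\begin{itemize}
\item Embeddings between big models are elementary. An elementary map on a small strong submodel is an embedding, by coherence.
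\item (Saturation) If $N, N'$ are big, an elementary map from a small subset of $N$ into $N'$ extends to any larger small subset. This is Theorem~\ref{climb}.
\item Since $\chi$ has cofinality $\omega$, a small elementary map between models of size $\chi$ extends to an isomorphism. In particular $\K$ is categorical in $\chi$.
\end{itemize}

Call a global type \emph{realized} if it is defined by a constant sequence.

\begin{lemma}
There are a nonrealized global type $p$ of a single element, and $S \leq \C$ of size $\rho_3$, such that $p$ is the only nonrealized global type extending $p|S$.
\end{lemma}
\begin{proof}
Otherwise we can choose nonrealized types $p_k$ and an increasing chain of models $M_k$ of size $\rho_3$, such that $p_k$ is based on $M_k$, $p_{k+1}|M_k = p_k|M_k$, and $p_{k+1} \neq p_k$. This contradicts Lemma~\ref{wf}.
\end{proof}

Fix $p$ and $S$, and enlarge $S$ so that every power $p^{\otimes n}$ is based on it. By saturation every big model contains an elementary copy of $S$. Henceforth each big model comes with such a copy, and all maps and submodels respect it. So it makes sense to realize $p^{\otimes n}$ over a small subset containing $S$, in any big model.

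A \emph{point} is a realization of $p|S$. If $M \leq N$ are big, a tuple $\ov{a} \in N^n$ is \emph{generic over} $M$ if it realizes $p^{\otimes n}$ over every such subset of $M$. By symmetry, subtuples and permutations of generic tuples are generic.

\begin{lemma}\label{points}
Let $M \leq N$ be big.
\begin{enumerate}
\item Every point of $N \setminus M$ is generic over $M$.
\item If $M \neq N$, then $N \setminus M$ contains a point.
\item If $\ov{a}$ is not generic over $M$, then this is witnessed by a subset of $M$ of size $\rho_3$.
\item If $M$ is the union of an increasing chain of big models $M_i$, and $\ov{a}$ is generic over each $M_i$, then $\ov{a}$ is generic over $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ov{a} \in N$, and let $S \subseteq A \subseteq M$ be small. Take a small $\sigma = \sigma^{\rho^+} \geq |A|$, and $M' \leq M$ of size $h(\sigma)$ containing $A$. Map $M'\ov{a}$ elementarily into $\C$. Lemma~\ref{global}(2) gives a global type $q$ which $\ov{a}$ realizes over all subsets of $M'$ of size $\sigma$. For (1), (3) and (4) it suffices to show that $q = p^{\otimes n}$.

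In (1), $q$ is nonrealized and extends $p|S$. In (3), if there is no such witness, apply Lemma~\ref{global}(1). In (4), we can suppose the chain has length $\leq \sigma$, by passing to a subchain covering $A$, and that $M' \cap M_i \leq M_i$ for all $i$. Then $q$ is based on some $M' \cap M_i$, and Lemma~\ref{global}(1) applies there.

Suppose (2) fails. Take $N_0 \leq N$ of size $h(\rho_3)$, not contained in $M$, such that $M_0 = N_0 \cap M \leq M$ has the same size and contains $S$. Map $N_0$ elementarily into $\C$, and stretch along $M_0$. By (S) we get bases $B \lneq B'$ which contain $S$ and have the same points. By Lemma~\ref{conj}, every base containing $S$ then has a proper extension without new points. Iterating $\mu^+$ times, we get $U \leq \C$ of size $\mu^+$ with at most $\mu$ points. But $U$ is isomorphic to $\C$ over $B$, and $\C$ has $\mu^+$ points.
\end{proof}

We note a consequence of (1):
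\begin{itemize}
\item[($*$)] Suppose $M \leq M' \leq N$ are big and $\ov{a} \in M'$ is generic over $M$. Then $M'$ contains every point $b \in N$ for which $\ov{a}b$ is not generic over $M$.
\end{itemize}

\subsection{Systems}

\begin{definition}
Let $\PP$ be a nonempty, downward closed family of subsets of some $m < \omega$. A \emph{system} in a big model $N$ consists of big models $M_u \leq N$ ($u \in \PP$), increasing with $u$, and a tuple $\ov{a} \in N^m$, such that:
\begin{itemize}
\item $\ov{a}$ is generic over $M_\emptyset$, and $\ov{a}_u = (a_i : i \in u)$ lies in $M_u$;
\item there is no point $b \in M_u$ with $\ov{a}_u b$ generic over $M_\emptyset$.
\end{itemize}
Its \emph{union} is $\ov{a} \cup \bigcup_u M_u$. It has \emph{size} $\chi$ if every $M_u$ does. An \emph{isomorphism} of systems is a compatible family of isomorphisms of the $M_u$, together with the map $\ov{a} \mapsto \ov{a}'$. A system is an $n$-\emph{cube} if $m = n$ and $\PP$ is the power set of $n$. It is an $n$-\emph{boundary} if $m = n$ and $\PP$ consists of the proper subsets of $n$.
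\end{definition}

A system \emph{extends} another with the same $\PP$ and $\ov{a}$ if each of its models extends the corresponding one. By Lemma~\ref{points}(4), the union of an increasing chain of systems is a system.

Let $D \subseteq N$ be small and let $U \subseteq N$. A small set $A_0 \subseteq U$ \emph{isolates} $D$ \emph{over} $U$ if for every small $F \subseteq U$, $tp(D/A_0)$ has just one extension to $A_0 F$. If there is such an $A_0$, then $D$ is \emph{isolated} over $U$. In that case the following are immediate.

\begin{itemize}
\item[(I1)] Let $F \subseteq U$ be small. If elementary maps on $A_0 F$ and on $A_0 D$, into the same model, agree on $A_0$, then their union is elementary.
\item[(I2)] If every small subset of $U' \supseteq U$ can be mapped elementarily into $U$ over $A_0$, then $A_0$ isolates $D$ over $U'$.
\end{itemize}

\begin{theorem}\label{cubes}
The following hold for every $n \geq 1$ and every $\chi = \chi_j$.
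\begin{itemize}
\item[$(P_n)$] Every $n$-boundary of size $\chi$ in $N$ can be completed to an $n$-cube of size $\chi$ in $N$. Every isomorphism between the boundaries of two $n$-cubes of size $\chi$ extends to the cubes.
\item[$(H_n)$] In an $n$-cube of size $\chi$, every small subset of $M_n$ is isolated over the union of the boundary.
\end{itemize}
\end{theorem}

The proof is by induction on $n$, for all $j$ at once, and runs through Section~\ref{allsmall}. Fix $n$, and assume the theorem in all smaller dimensions.

\begin{lemma}\label{tv}
Consider systems of size $\chi$ in which every $u \in \PP$ has fewer than $n$ elements.
\begin{enumerate}
\item Let $(M_u : u \in \PP)$, $\ov{a}$ be such a system, with union $U$. Let $t \subseteq m$, and let $(M^-_u : u \in \PP, u \subseteq t)$, $\ov{a}_t$ be another, with $M^-_u \leq M_u$ and with union $U^-$. Then every small $X \subseteq U$ has an elementary map into $U^-$ which fixes $X \cap U^-$, sends $X \cap M_u$ into $M^-_{u \cap t}$, and sends those $a_i \in X$ with $i \notin t$ into $M^-_\emptyset$.
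\item An isomorphism between such systems is an elementary map of their unions.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $|\PP|$. Suppose $\PP = \{\emptyset\}$. Then (2) holds because $p^{\otimes m}$ is based on $S$. For (1), first move $X \cap M_\emptyset$ into $M^-_\emptyset$ over $S \cup (X \cap M^-_\emptyset)$. This remains elementary when extended by the identity on $\ov{a}$. The tuple $\ov{a}_{m \setminus t}$ realizes a power of $p$ over the image together with $S\ov{a}_t$. By saturation, $M^-_\emptyset$ contains copies over $S$ of arbitrarily large small families converging to that power. So $\ov{a}_{m \setminus t}$ can be moved into $M^-_\emptyset$ as well.

Now let $w \neq \emptyset$ be maximal in $\PP$. Let $U'$ be the union of the system with $w$ removed, and let $\partial M_w$ be the union of the boundary of the cube below $w$. Let $X$ be given, and put $D = X \cap M_w$. By $(H_{|w|})$ some $A_0$ isolates $D$ over $\partial M_w$. By (I2), and the inductive hypothesis with $w$ in place of $t$, it isolates $D$ over $U'$. Now (2) follows from (I1) and the inductive hypothesis.

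For (1), if $w \subseteq t$ let $D^- = X \cap M^-_w$. In the same way, some $A^-_0 \subseteq \partial M^-_w$ isolates $D^-$ over $U'$. If $w \not\subseteq t$, let $D^- = A^-_0 = \emptyset$. Apply the inductive hypothesis to $(X \cap U') \cup A_0 \cup A^-_0$, obtaining $f$. By (I1), $f \cup \mathrm{id}_{D^-}$ is elementary, and it sends $A_0 D^-$ into $M^-_{w \cap t}$. By saturation, its restriction to $A_0 D^-$ extends to an elementary map $g : A_0 D \to M^-_{w \cap t}$. By (I1) again, $f \cup g$ is elementary, and it is as required.
\end{proof}

\subsection{Isolated Types are Dense}

By the inductive hypothesis, any two $n$-boundaries of size $\chi$ are isomorphic. Also we can build one of size $\chi_0$ inside $\C$, starting from some $\ov{a} \models p^{\otimes n}|M_\emptyset$. Stretch it along $M_\emptyset$ as in Lemma~\ref{transfer}. Include functions which assign to each point $b \in M_u$ a set witnessing that $\ov{a}_u b$ is not generic, as in Lemma~\ref{points}(3).

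The result is a blueprint $\F$ of size $\rho_3$ with sub-blueprints $\F_u$ ($u \subsetneq n$) and constants $\ov{a}$. By Lemma~\ref{transfer} and (S), these form an $n$-boundary in $\F(I)$ whenever $\chi_0 \leq |I| \leq \mu$. In this subsection $\F$ is any blueprint with these properties. Write $A(I) = \ov{a} \cup \bigcup_u \F_u(I)$.

Let $I$ be a $\chi^+$-saturated dense order without endpoints, of size $2^\chi$, and let $N = \F(I)$.

\begin{lemma}\label{dense}
For all small $I_0 \subseteq I$ and $D \subseteq N$, some $D' \equiv_{A(I_0)} D$ in $N$ is isolated over $A(I)$.
\end{lemma}
\begin{proof}
Suppose not. Let $\kappa = |D| + |I_0| + \rho_3$, let $\kappa' = h(2^\kappa)$, and let $\nu = 2^{\kappa'}$. Let $\tau$ be least with $2^\tau > \nu$, so that $\tau \leq 2^{<\tau} \leq \nu$. By Lemma~\ref{fill}, two $\kappa$-tuples from $N$ that differ in type over a small subset of $A(I)$ already differ over some $A(K)$ with $|K| \leq \kappa'$.

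We build a tree of types of height $\tau$. In order to pass limit levels we attach a blueprint to each node. Precisely, for $\xi \leq \tau$ and $\eta \in 2^\xi$ we define:

\begin{itemize}
\item a functor $E_\xi$ from linear orders to linear orders, commuting with directed unions, with $I_0 \subseteq E_\xi(\emptyset)$ and $|Y| \leq |E_\xi(Y)| \leq |Y| + \nu$;
\item a blueprint $\F_\eta$ of size $\leq \nu$ containing $\ov{a}$ and the blueprints $\F_u \circ E_\xi$, so that these form an $n$-boundary in $\F_\eta(\chi)$;
\item a copy of $D$ in $\F_\eta(\emptyset)$, whose type over $A(I_0)$ in $\F_\eta(\chi)$ is the given one.
\end{itemize}

These increase along branches. At limits we take direct limits, using Lemma~\ref{points}(4). To start, choose $I_1 \supseteq I_0$ of size $\leq \kappa$ with $D \subseteq \F(I_1)$, let $E_0(Y) = I_1 + Y$, and put $\F \circ E_0$ at the root.

Suppose level $\xi$ is defined. Let $Z = h(\nu)$, and identify $E_\xi(Z)$ with a suborder of $I$ over $I_0$. By Lemma~\ref{tv}(2), $A(E_\xi Z)$ has the same type in $\F_\eta(\chi)$ as in $\F(E_\xi \chi)$, and hence the same type as in $N$. So there is an elementary map $e_{\eta 0} : \F_\eta(Z) \to N$ over $A(E_\xi Z)$. By assumption $A(E_\xi Z)$ does not isolate $e_{\eta 0} D$. So there is a second such map $e_{\eta 1}$, and a set $K_\eta \subseteq I$ of size $\leq \kappa'$, such that $e_{\eta 0} D$ and $e_{\eta 1} D$ have different types over $A(K_\eta)$.

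Stretch along $Z$ the model $N$, the inclusion $E_\xi(Z) \subseteq I$, all the maps $e_{\eta i}$ for $\eta \in 2^\xi$, and the elements of all the $K_\eta$. These are at most $\nu$ objects. Let $E_{\xi+1}(Y) = I^*$, and let $\F_{\eta i} = \F \circ E_{\xi+1}$. We embed $E_\xi(Y)$ into $E_{\xi+1}(Y)$ through $E_\xi(Z^*)$, and $\F_\eta(Y)$ into $\F_{\eta i}(Y)$ by $e^*_{\eta i}$. By (S), the two copies of $D$ still differ over $A(K_\eta)$.

Finally let $K \subseteq E_\tau(\emptyset)$ be the union of all the $K_\eta$. By Lemma~\ref{tv}(2), $A(K)$ has the same type in all the models $\F_\eta(\chi)$, $\eta \in 2^\tau$. So the copies of $D$ give $2^\tau$ types over one set of size $\leq \nu$. Since $\nu^\kappa = \nu$, this contradicts (C).
\end{proof}

\begin{proof}[Proof of $(P_n)$]
We choose increasing small $I_k \subseteq I$, whose sizes have supremum $\chi$, and small $D_k \leq N$. We require that $A(I_k)$ isolate $D_k$ over $A(I)$, and that $D_k \cup A(I_k) \subseteq D_{k+1}$. Any isolated small $D_0 \leq N$ will do to start.

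Given $D_k$ and $I_k$, take a small $D \leq N$ containing $D_k \cup A(I_k)$. Lemma~\ref{dense} gives $D' \equiv_{A(I_k)} D$ which is isolated by some $A(I_{k+1})$. The copy of $D_k$ inside $D'$ has the same type over $A(I_{k+1})$ as $D_k$, by isolation. So we can move $D'$ over $A(I_{k+1})$ to a model $D_{k+1}$ containing $D_k$.

Let $I_\omega = \bigcup_k I_k$ and $M = \bigcup_k D_k$. Then $M$ has size $\chi$ and contains the boundary $(\F_u(I_\omega))$. We check that it completes this boundary to a cube. Suppose $b \in D_k$ is a point with $\ov{a}b$ generic over $\F_\emptyset(I_\omega)$. Apply Lemma~\ref{tv}(1) to the system with tuple $\ov{a}b$, taking $t = n$. It gives $b' \in \F_\emptyset(I_\omega)$ with $b' \equiv_{A(I_k)} b$. By isolation $b = b'$, which is absurd.

Let $f$ be an isomorphism from this boundary onto a boundary in a big model $N'$. It is elementary by Lemma~\ref{tv}(2). Using (I1) and saturation alternately, extend $f \restriction A(I_k)$ to $D_k$, for each $k$ in turn. The union is an embedding $M \to N'$ extending $f$. Since all $n$-boundaries of size $\chi$ are isomorphic, this proves the first half of $(P_n)$.

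Suppose $N'$ is itself the top of a cube over the second boundary. By ($*$) the image of $M$ contains every point of $N'$, so it equals $N'$ by Lemma~\ref{points}(2). This proves the second half.
\end{proof}

\subsection{Isolating All Small Sets}\label{allsmall}

We now have $(P_n)$ at every $\chi_j$. This does not yet give $(H_n)$, since a small subset of $\bigcup_k D_k$ need not lie in any one $D_k$. To close the gap at $\chi = \chi_j$ we use $\chi' = \chi_{j+1}$.

Stretching a cube instead of a boundary, we get a blueprint $\G$ as in the last subsection, such that $\G(I)$ completes the $\G_u(I)$ to an $n$-cube. Again $A(I)$ denotes the union of the boundary. By $(P_n)$, every $n$-cube of size $\chi$ or $\chi'$ is isomorphic to $\G(I)$, for any order $I$ of that size.

\begin{lemma}\label{step}
Every $n$-cube $(M_u)$ of size $\chi$ extends to an $n$-cube of size $\chi$ over whose boundary every small subset of $M_n$ is isolated.
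\end{lemma}
\begin{proof}
We can suppose the cube is $\G(I_0)$. Its top is small in the sense of $\chi'$. Apply Lemma~\ref{dense} at $\chi'$ to this top, over $A(I_0)$, and use the resulting copy as $D_0$ in the proof of $(P_n)$ at $\chi'$. We obtain an $n$-cube of size $\chi'$ extending $(M_u)$, over whose boundary $M_n$ is isolated in the sense of $\chi'$.

Identify the larger cube with $\G(L)$, where $L$ is the set of nonempty finite sequences from $\chi' \times \mathbb{Q}$, ordered lexicographically. Between any two elements of $L$ there is an increasing sequence of length $\chi$, and a subset of $L$ of size $\chi$ has at most $\chi$ gaps. Choose $L_0 \subseteq L$ of size $\chi$ with $M_n \subseteq \G(L_0)$ and each $M_u \subseteq \G_u(L_0)$. Add to $L_0$ two elements of each of its gaps, or one if the gap is a singleton. Then add an increasing sequence of length $\chi$ between any two elements obtained so far. Call the result $L_1$. We show that $\G(L_1)$ is the required extension.

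Let $D \subseteq M_n$ be small. Take $J_0 \subseteq L_0$ of small size $\leq \kappa$, where $\kappa \geq \rho_3$, with $D \subseteq \G(J_0)$. Let $\kappa' = h(2^\kappa)$. By the choice of $L_1$, some small $K \subseteq L_1$ is $\kappa'$-thick in $L$ over $J_0$. We claim that $A(K)$ isolates $D$ over $A(L_1)$.

If not, some $D' \equiv_{A(K)} D$ in $\G(L)$ differs from $D$ over a small subset of $A(L)$. By Lemma~\ref{fill} it differs over some $A(K')$ with $|K'| \leq \kappa'$. Choose $J_1 \supseteq J_0 \cup K'$ of size $\leq \kappa'$ with $D' \subseteq \G(J_1)$. Apply Lemma~\ref{fill} to $J_0 \subseteq J_1 \subseteq L$ and $K$. We get an order $L^* \supseteq J_1$, which we can shrink to size $\chi'$, and an embedding $\pi : L \to L^*$ over $J_0$, with $D' \equiv_{A(\pi L)} D$.

Now $\pi$ fixes $D$. So $D$ is isolated over $A(\pi L)$ in the sense of $\chi'$. By Lemma~\ref{tv}(1) at $\chi'$ and (I2), the same subset of $A(\pi L)$ isolates $D$ over $A(L^*)$. But $D$ and $D'$ differ over $A(K') \subseteq A(L^*)$, a contradiction.
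\end{proof}

\begin{proof}[Proof of $(H_n)$]
Let $\kappa < \chi$ be infinite. Apply Lemma~\ref{step} $\kappa^+$ times, taking unions at limits. The result is an $n$-cube of size $\chi$. A subset of its top of size $\kappa$ appears at some stage, and is isolated over the boundary at the next stage. It stays isolated over the final boundary, by Lemma~\ref{tv}(1) and (I2). Since all $n$-cubes of size $\chi$ are isomorphic and $\kappa$ was arbitrary, $(H_n)$ follows.
\end{proof}

This completes the proof of Theorem~\ref{cubes}.

\subsection{Proof of Theorem~\ref{main}}

Take $\chi = \chi_0$. We have seen that $\K$ is categorical in $\chi$. Let $\lambda > \chi$. There is a model of size $\lambda$, namely $\Phi(\lambda)$.

Let $N$ be any model of size $\lambda$. Choose a copy of $S$ in $N$, and $M_\emptyset \leq N$ of size $\chi$ containing it. Let $J \subseteq N$ be a maximal set of points such that every finite tuple of distinct elements of $J$ is generic over $M_\emptyset$. By induction on $|u|$, use $(P_{|u|})$ to choose $M_u \leq N$ of size $\chi$ for each finite $u \subseteq J$, so that $(M_v : v \subseteq u)$ is a cube with tuple $u$.

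The directed union of the $M_u$ is a strong submodel of $N$. By ($*$) and the maximality of $J$, it contains every point of $N$. So it equals $N$, by Lemma~\ref{points}(2). In particular $|J| = \lambda$.

Let $N'$ be another model of size $\lambda$, and choose $J'$ and $(M'_u)$ in the same way. Fix a bijection $\pi : J \to J'$, and an isomorphism $f_\emptyset : M_\emptyset \to M'_\emptyset$ respecting $S$. By induction on $|u|$, $(P_{|u|})$ gives isomorphisms $f_u : M_u \to M'_{\pi u}$ extending $\pi \restriction u$ and all $f_v$ with $v \subsetneq u$. Their union is an isomorphism from $N$ onto $N'$. \qed

\end{document}
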